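\documentclass[a4paper]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcounter{bean}
\newenvironment{letterlist}{\begin{list}{\rm ({\alph{bean}})}
      {\usecounter{bean}\setlength{\rightmargin}{\leftmargin}}}
      {\end{list}}

\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\cptwo}{\mathbb{C}P^{2}}
\newcommand{\hp}{\mathbb{H}P}
\newcommand{\qqed}{\hfill\Box}

\begin{document}

\title[The category of $Sp(n)$]{The Lusternik--Schnirelmann category of $Sp(n)$
grows subquadratically}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Lusternik--Schnirelmann category of $Sp(n)$ is $o(n^{2})$. We also
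improve the known upper bound for every $n\geq 4$, and the known lower bound for
all large $n$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $X$ be a path-connected $CW$-complex. Its \emph{Lusternik--Schnirelmann category}
$\cat(X)$ is the least integer $c$ such that $X$ can be covered by $c+1$ open sets,
each contractible in $X$. On a closed manifold it bounds from below the number of
critical points of a smooth function~\cite{CLOT}, and on a connected Lie group it
agrees with the topological complexity~\cite{F}.

The first problem on Ganea's list~\cite{G} asks for the category of familiar manifolds,
among them the Lie groups. Answers are known for $U(n)$ and $SU(n)$~\cite{Si}, and for
several groups of low rank, including $Sp(2)$~\cite{Sc}; $Sp(3)$~\cite{FGST,IM};
$Spin(7)$ and $Spin(8)$~\cite{IM}; and $Spin(9)$~\cite{IK}. The symplectic groups
$Sp(1)$, $Sp(2)$ and $Sp(3)$ have categories $1$, $3$ and $5$. For $n\geq 4$ the best
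bounds in the literature are, to our knowledge,
\begin{equation}
  \label{known}
  n+2\leq\cat(Sp(n))\leq\frac{n(n+1)}{2}.
\end{equation}
The lower bound is due to Iwase and Mimura~\cite{IM}, and the upper bound to
Mac\'{\i}as-Virg\'{o}s and Pereira-S\'{a}ez~\cite{MP}. Hunziker and Sepanski~\cite{HS}
proposed the sharper estimate
\begin{equation}
  \label{HSbound}
  \cat(Sp(n))\leq\left\lfloor\frac{(n+2)^{2}}{4}\right\rfloor-1.
\end{equation}
Both upper bounds are quadratic in $n$, as is the dimension $2n^{2}+n$ of $Sp(n)$.
It has remained open whether the category itself grows quadratically. In this paper
we show that it does not.

\begin{theorem}
   \label{main}
   $\displaystyle\lim_{n\to\infty}\frac{\cat(Sp(n))}{n^{2}}=0$.
\end{theorem}

We also improve both sides of~(\ref{known}).

\begin{theorem}
   \label{bounds}
   The category of $Sp(n)$ satisfies:
   \begin{letterlist}
      \item $\cat(Sp(4))\leq 8$ and $\cat(Sp(5))\leq 11$;
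      \item if $n\geq 6$ then
            \[\cat(Sp(n))\leq\max\left\{\left\lfloor\frac{n^{2}+3n}{4}\right\rfloor+2,\
                \left\lceil\frac{2n^{2}+n-3}{6}\right\rceil\right\};\]
      \item if $n$ is sufficiently large then $\cat(Sp(n))\geq n+3$.
   \end{letterlist}
\end{theorem}

\begin{corollary}
   \label{HScor}
   The inequality~(\ref{HSbound}) holds for $n\leq 10$ and for all sufficiently
   large~$n$.
\end{corollary}

These statements call for two remarks. The first concerns their scope. We do not
determine $\cat(Sp(n))$ for any $n\geq 4$. Theorem~\ref{main} rests on the Nilpotence
Theorem and comes with no explicit rate, so~(\ref{HSbound}) is left open for a finite
but unspecified set of $n$. Remark~\ref{rate} explains what a quantitative form of
nilpotence would give.

The second concerns the method, which in part resembles the work of So and
Theriault~\cite{ST} on $Sp(2)$-gauge groups. They decide whether a fibration over
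$Sp(2)$ has a section by following an obstruction on the top cell after $S^{4}$ has
been replaced by $\cptwo$, a change which kills multiples of the Hopf map $\eta$. We
put the same question to the Ganea fibrations over $Sp(n)$. Stably there is again a
single obstruction, carried by the top cell. Their obstruction survives the passage
to $\cptwo$, whereas ours dies and so is divisible by $\eta$. Repeating this four times
gives the explicit upper bounds. For Theorem~\ref{main}, the relation $\eta^{4}=0$ is
replaced by the Hopkins--Smith vanishing curve for complex cobordism. A separate
argument turns a stable section into an actual one, at the cost of a logarithmic factor.

\section{Reformulating the problem}
\label{sec:frame}

Here we record the results to be quoted for Theorem~\ref{main} and isolate the two
steps that need proof. Let $X$ be a pointed, connected, finite $CW$-complex. For
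fibrations $E$ and $E'$ over $X$, write $E\ast E'$ for their fibrewise join. Let
$P\to X$ be the path fibration and let $P^{\ast j}$ be its $j$-fold fibrewise join.
The following is due to Ganea and Schwarz (see~\cite{CLOT}).

\begin{theorem}
   \label{Ganea}
   The inequality $\cat(X)\leq j-1$ holds if and only if $P^{\ast j}\to X$ has a
   section.~$\qqed$
\end{theorem}

We work with parametrized spectra over $X$, as in~\cite{ABG}. Taking the fibre at the
basepoint identifies these with modules over $\Sigma^{\infty}_{+}\Omega X$. Let
$\sph_{X}$ be the constant sphere spectrum and let $\wedge$ be the fibrewise smash
product. For a fibration $E\to X$, define $K(E)$ and the \emph{Euler class} $e(E)$
by the cofibration of parametrized spectra
\[\Sigma^{\infty}_{+}E\longrightarrow\sph_{X}\stackrel{e(E)}{\longrightarrow}K(E).\]

\begin{lemma}
   \label{join}
   There is an equivalence $K(E\ast E')\simeq K(E)\wedge K(E')$ under which
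   $e(E\ast E')$ corresponds to $e(E)\wedge e(E')$.
\end{lemma}

\begin{proof}
The join is the fibrewise homotopy pushout of $E\leftarrow E\times_{X}E'\rightarrow E'$.
So $\Sigma^{\infty}_{+}(E\ast E')\to\sph_{X}$ is the pushout product of the
corresponding maps for $E$ and $E'$. The cofibre of a pushout product is the smash
product of the cofibres.
\end{proof}

Put $K=K(P)$ and $e=e(P)$. By Lemma~\ref{join}, the Euler class of $P^{\ast j}$ is
the smash power $e^{j}\colon\sph_{X}\to K^{j}$, where $K^{j}=K^{\wedge j}$.

A spectrum is \emph{connective} if its homotopy groups vanish in negative degrees, and
of \emph{finite type} if they are finitely generated. Let $I$ be the fibre of the unit
$\sph\to MU$. An element of $\pi_{t}(Y)$ has \emph{filtration at least~$s$} if it is in
the image of $\pi_{t}(I^{\wedge s}\wedge Y)$. This is the Adams--Novikov filtration. If
$f\colon Y\to Y'$ is a map such that $MU\wedge f$ is null homotopic, then $f$ lifts to
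$I\wedge Y'$, so $f$ raises filtration by at least one. At a prime $p$, the filtration
can equally be defined using $BP$.

The next result is the vanishing curve of Hopkins and Smith. It is a consequence of
the Nilpotence Theorem~\cite{DHS}, and an account is given by Mathew~\cite{M}; see
also~\cite{HPS}.

\begin{theorem}
   \label{curve}
   Let $p$ be a prime and let $\varepsilon>0$. There is a constant $C$ such that, for
   every $p$-local connective spectrum $Y$ and every $t\geq 0$, each element of
   $\pi_{t}(Y)$ of filtration greater than $\varepsilon t+C$ is zero.~$\qqed$
\end{theorem}

\begin{corollary}
   \label{intcurve}
   For each $\varepsilon>0$ there is a constant $C$ for which the conclusion of
   Theorem~\ref{curve} holds for all connective spectra $Y$, without localizing.
\end{corollary}

\begin{proof}
An element is zero if it is zero at every prime. At $p$, the fibre of $\sph\to BP$ has
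its bottom cell in dimension $2p-3$. So a nonzero element of $\pi_{t}(Y)_{(p)}$ has
filtration at most $t/(2p-3)$. Hence $C=0$ works for all but finitely many primes, and
Theorem~\ref{curve} deals with the others.
\end{proof}

Two things remain to be done. We must obtain a section from the vanishing of an Euler
class, far outside the stable range. And we must show that for $X=Sp(n)$ the class
$e^{j}$ has high filtration. These are the subjects of Sections~\ref{sec:method}
and~\ref{sec:filtration}.

\section{A method for turning stable sections into sections}
\label{sec:method}

In the stable range the Euler class is a complete obstruction to a section; see Klein
and Williams~\cite{KW}, and Rudyak~\cite{Ru} for a related use of stable sections in
category theory. We need that argument in a form which can be iterated.

\begin{lemma}
   \label{double}
   Let $E\to X$ be a fibration with $m$-connected fibres, where $m\geq 1$. If $e(E)$
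   is null homotopic, then there is a fibration $E'\to X$ with $2m$-connected fibres
   and a map $E'\to E$ over $X$.
\end{lemma}

\begin{proof}
For a space $F$, let $\Phi(F)$ be the homotopy fibre of
$\Omega^{\infty}\Sigma^{\infty}_{+}F\to\Omega^{\infty}\sph$ over the point $1$. There
is a natural map $F\to\Phi(F)$. A choice of basepoint in $F$ identifies it with the
stabilization $F\to\Omega^{\infty}\Sigma^{\infty}F$. If $F$ is $m$-connected then this
map is $(2m+1)$-connected by the Freudenthal Suspension Theorem, so its homotopy fibres
are $2m$-connected.

Applying $\Phi$ fibrewise gives a map $E\to\Phi(E)$ over $X$. A section of $\Phi(E)$ is
the same as a lift of the identity map of $\sph_{X}$ to $\Sigma^{\infty}_{+}E$. Such a
lift exists because $e(E)$ is null homotopic. Let $E'$ be the homotopy pullback of
$E\to\Phi(E)$ along this section. The fibres of $E'\to X$ are homotopy fibres of the
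maps $F\to\Phi(F)$, so they are $2m$-connected.
\end{proof}

The Euler class of $E'$ need not vanish. However, it does vanish after taking the join
with a fibration whose Euler class is zero, and this lets us repeat the construction.

\begin{proposition}
   \label{method}
   Let $X$ be a $2$-connected finite $CW$-complex of dimension $d$, and let $b,k\geq 1$.
   If $e^{b}$ is null homotopic and $2^{k}(3b-2)\geq d-1$, then $\cat(X)\leq kb-1$.
\end{proposition}

\begin{proof}
Put $D=P^{\ast b}$ and $m=3b-2$. The fibre of $D$ is the $b$-fold join of the
simply-connected space $\Omega X$, so it is $m$-connected. By hypothesis $e(D)$ is
null homotopic. We construct, for each $i\geq 1$, a fibration $E_{i}\to X$ with
$2^{i}m$-connected fibres and a map $E_{i}\to P^{\ast ib}$ over $X$.

For $i=1$, apply Lemma~\ref{double} to $D$. Now suppose that $E_{i}$ is given. The
fibration $E_{i}\ast D$ has $2^{i}m$-connected fibres and maps to
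$P^{\ast ib}\ast D=P^{\ast(i+1)b}$. By Lemma~\ref{join} its Euler class is
$e(E_{i})\wedge e(D)$, which is null homotopic. Applying Lemma~\ref{double} to
$E_{i}\ast D$ gives $E_{i+1}$.

The fibres of $E_{k}$ are $(d-1)$-connected, so $E_{k}$ has a section by obstruction
theory. Therefore $P^{\ast kb}$ has a section, and Theorem~\ref{Ganea} completes
the proof.
\end{proof}

\section{Estimating the filtration of $e^{j}$}
\label{sec:filtration}

From now on $X=Sp(n)$ and $d=2n^{2}+n$. Let $\Lambda$ be the ring spectrum
$MU\wedge\Sigma^{\infty}_{+}\Omega Sp(n)$ and let $A=\pi_{\ast}(\Lambda)$. Parametrized
$MU$-modules over $Sp(n)$ are the same as $\Lambda$-modules.

\begin{lemma}
   \label{poly}
   There is an isomorphism of augmented algebras $A\cong MU_{\ast}[z_{1},\ldots,z_{n}]$,
   where $z_{i}$ has degree $4i-2$. In particular, $MU_{\ast}$ has projective dimension
   at most $n$ as an $A$-module.
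\end{lemma}

\begin{proof}
As $\Omega Sp(n)$ is homotopy commutative, its Pontrjagin rings are commutative. By
induction on $n$, the homology Serre spectral sequence of
$\Omega Sp(n-1)\to\Omega Sp(n)\to\Omega S^{4n-1}$ is concentrated in even degrees and
so collapses. Thus $H_{\ast}(\Omega Sp(n);\mathbb{Z})$ is a polynomial ring on classes
of degrees $4i-2$ for $1\leq i\leq n$. The Atiyah--Hirzebruch spectral sequence for $A$
then collapses as well, and we may take $z_{i}$ to be a lift of the $i^{th}$ generator
to the augmentation ideal. The Koszul complex on $z_{1},\ldots,z_{n}$ is a free
resolution of $MU_{\ast}$ of length $n$.
\end{proof}

Let $M_{j}$ be the $A$-module $\pi_{\ast}(MU\wedge K^{j})$, so that $M_{0}=MU_{\ast}$.
The fibre of $K^{j}$ is the suspension spectrum of $(\Sigma\Omega Sp(n))^{\wedge j}$,
so $M_{j}$ is free over $MU_{\ast}$. Let
\[t_{j}=e\wedge 1\colon K^{j}\longrightarrow K^{j+1}.\]
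Then $e^{j+1}=t_{j}\circ e^{j}$.

\begin{lemma}
   \label{syzygy}
   The map $t_{j}$ induces the zero map $M_{j}\to M_{j+1}$. If $j\geq n$ then $M_{j}$
   is a projective $A$-module.
\end{lemma}

\begin{proof}
There is a cofibration
\[\Sigma^{\infty}_{+}P\wedge K^{j}\longrightarrow K^{j}
     \stackrel{t_{j}}{\longrightarrow}K^{j+1}.\]
If $\iota$ is the inclusion of the basepoint then $\Sigma^{\infty}_{+}P\simeq\iota_{!}\sph$.
By the projection formula, the left map is the counit
$\iota_{!}\iota^{\ast}K^{j}\to K^{j}$. After smashing with $MU$ it therefore induces the
action map $A\otimes_{MU_{\ast}}M_{j}\to M_{j}$, which is onto. So $t_{j}$ induces
zero, and there is an exact sequence of $A$-modules
\[0\longrightarrow\Sigma^{-1}M_{j+1}\longrightarrow A\otimes_{MU_{\ast}}M_{j}
     \longrightarrow M_{j}\longrightarrow 0\]
whose middle term is free. Up to a shift in degree, $M_{j}$ is thus a $j^{th}$ syzygy of
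$MU_{\ast}$. By Lemma~\ref{poly} it is projective for $j\geq n$.
\end{proof}

\begin{lemma}
   \label{null}
   If $j\geq n$ then $MU\wedge t_{j}$ is null homotopic as a map of parametrized spectra.
\end{lemma}

\begin{proof}
By Lemma~\ref{syzygy} the $\Lambda$-module $MU\wedge K^{j}$ has projective homotopy
groups. A $\Lambda$-module map out of it is therefore determined up to homotopy by its
effect on homotopy groups~\cite[Chapter~IV]{EKMM}. By Lemma~\ref{syzygy} again, this
effect is zero for $MU\wedge t_{j}$.
\end{proof}

Let $\Gamma(K^{j})$ be the spectrum of sections of $K^{j}$ over $Sp(n)$, and put
\[Y_{j}=\Sigma^{d-3j}\,\Gamma(K^{j}).\]
The homotopy class of $e^{j}$ is an element of $\pi_{0}(\Gamma(K^{j}))=\pi_{d-3j}(Y_{j})$.
(Under Atiyah duality it is the obstruction to lifting the stable top cell of $Sp(n)$
to $P^{\ast j}$, although we will not use this.)

\begin{proposition}
   \label{filtration}
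   The spectrum $Y_{j}$ is connective and of finite type. If $j\geq n$ then
   $e^{j}\in\pi_{d-3j}(Y_{j})$ has filtration at least $j-n$.
\end{proposition}

\begin{proof}
The fibre of $K^{j}$ is of finite type and has its bottom cell in dimension $3j$, while
the base is a finite complex of dimension $d$. This gives the first assertion. As the
base is finite, $\Gamma$ commutes with smashing with $MU$. So Lemma~\ref{null} shows
that $MU\wedge\Gamma(t_{i})$ is null homotopic for $i\geq n$. The class $e^{j}$ is the
image of $e^{n}$ under the $j-n$ maps $\Gamma(t_{n}),\ldots,\Gamma(t_{j-1})$, each of
which raises filtration.
\end{proof}

For example, the obstructions for $Sp(2)$ and $Sp(3)$ found in~\cite{Sc} and~\cite{FGST}
are $\eta$ and $\nu^{2}$. Their degrees and filtrations are those given by
Proposition~\ref{filtration} for $(n,j)=(2,3)$ and $(3,5)$.

We can now prove the main theorem.

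\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\delta$ with $0<\delta<1/3$. Let $C$ be the constant in Corollary~\ref{intcurve}
for $\varepsilon=\delta/2$, and put
\[b=\lceil\delta d\rceil,\qquad k=\lceil\log_{2}(1/\delta)\rceil.\]
As $d=2n^{2}+n$, for all large $n$ we have $b-n>\varepsilon d+C$. By
Proposition~\ref{filtration}, $e^{b}$ is an element of filtration at least $b-n$ in a
homotopy group of degree at most $d$ of a connective spectrum. So $e^{b}=0$ by
Corollary~\ref{intcurve}. Also $2^{k}(3b-2)\geq b/\delta\geq d$. Hence
Proposition~\ref{method} gives $\cat(Sp(n))<kb$ for all large $n$. It follows that
\[\limsup_{n\to\infty}\frac{\cat(Sp(n))}{2n^{2}+n}\leq\delta\,\lceil\log_{2}(1/\delta)\rceil.\]
The right side tends to zero with $\delta$.
\end{proof}

\begin{remark}
\label{rate}
Suppose that the bound $\varepsilon t+C$ in Corollary~\ref{intcurve} could be replaced
by $O(t^{\alpha})$ for some $\alpha$ with $1/2\leq\alpha<1$. Then we could take
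$b=O(n^{2\alpha})$ and $k=O(\log n)$ above, and obtain
$\cat(Sp(n))=O(n^{2\alpha}\log n)$. We do not know of such a bound.
\end{remark}

\section{Preliminary information for Theorem~\ref{bounds}~(a) and~(b)}
\label{sec:prelim}

Explicit bounds require an explicit substitute for Corollary~\ref{intcurve}. We obtain
one by comparing a spectrum with its smash product with
$C\eta=\Sigma^{-2}\Sigma^{\infty}\cptwo$. The underlying fact, that the Adams--Novikov
$E_{2}$-term is $\eta$-periodic above a line of slope $1/5$, is well known; see Andrews
and Miller~\cite{AM}. We need constants that are valid for all connective spectra, so
we give the details.

Throughout this section $Y$ is a connective spectrum of finite type. Define $V(s)$ for
$s\geq 0$ by
\[V(4i)=20i,\quad V(4i+1)=20i+3,\quad V(4i+2)=20i+6,\quad V(4i+3)=20i+11.\]
Note that $V(s)\geq 5s-4$ and $V(s+1)\geq V(s)+3$.

\begin{lemma}
   \label{ext}
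   If $t<V(s)$ then $\Ext^{s,t+s}_{MU_{\ast}MU}(MU_{\ast},MU_{\ast}(Y\wedge C\eta))=0$.
\end{lemma}

\begin{proof}
Localize at a prime $p$ and replace $MU$ by $BP$. Filter the cobar complex by powers of
the invariant ideal $J=(p,v_{1},v_{2},\ldots)$, as in the algebraic Novikov spectral
sequence~\cite[Section~4.4]{Rav}. The associated graded complex is the cobar complex of
the Hopf algebra $R=BP_{\ast}BP/J=\mathbb{F}_{p}[t_{1},t_{2},\ldots]$ with coefficients in
\[N=\mbox{gr}\,BP_{\ast}(Y)\otimes H_{\ast}(C\eta;\mathbb{F}_{p}).\]
In each bidegree the cobar complex is a finitely generated $\mathbb{Z}_{(p)}$-module, on
which the filtration induces the $p$-adic topology. So it suffices to show that
$\Ext^{s,t+s}_{R}(\mathbb{F}_{p},N)=0$ for $t<V(s)$.

Suppose that $p=2$. Halving degrees identifies $R$ with the dual Steenrod algebra and
$H_{\ast}(C\eta;\mathbb{F}_{2})$ with the homology of the mod-$2$ Moore spectrum. So the
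even and odd degree parts of $N$ correspond to modules over the Steenrod algebra which
vanish in negative degrees and are free over $E[Sq^{1}]$. For such a module,
Adams~\cite{A} showed that $\Ext^{s,u}=0$ if $u<T(s)$, where
\[T(4i)=12i,\quad T(4i+1)=12i+2,\quad T(4i+2)=12i+4,\quad T(4i+3)=12i+7.\]
The claim follows because $V(s)=2T(s)-s$.

Suppose that $p$ is odd. Filtering $N$ by degree reduces the claim to the case
$N=\mathbb{F}_{p}$. By the May spectral sequence, $\Ext_{R}(\mathbb{F}_{p},\mathbb{F}_{p})$
is then a subquotient of $E[h_{i,j}]\otimes\mathbb{F}_{p}[b_{i,j}]$, where $i\geq 1$ and
$j\geq 0$. Here $h_{i,j}$ has $(s,t)=(1,2p^{j}(p^{i}-1)-1)$ and $b_{i,j}$ has
$(s,t)=(2,2p^{j+1}(p^{i}-1)-2)$. Every generator satisfies $t\geq 5s$, apart from
$h_{1,0}$ at $p=3$, which has $t=3$. So every monomial satisfies $t\geq 5s-2$. If $s$ is
even and $h_{1,0}$ occurs, then so does a second exterior generator, and this has
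$t\geq 11$. So for even $s$ every monomial satisfies $t\geq 5s$. In both cases
$t\geq V(s)$.
\end{proof}

\begin{lemma}
   \label{divide}
   Suppose that $s\geq 1$ and $t<V(s)$. Then:
   \begin{letterlist}
      \item every element of $\pi_{t}(Y\wedge C\eta)$ of filtration at least $s$ is zero;
      \item every $x\in\pi_{t}(Y)$ of filtration at least $s$ has the form $x=\eta x'$,
            where $x'\in\pi_{t-1}(Y)$ has filtration at least $s-1$.
   \end{letterlist}
\end{lemma}

\begin{proof}
For a bounded below spectrum $Z$ and an integer $w$, let
\[F^{w}Z=\Tot\bigl(\tau_{\geq w}(MU^{\wedge(\bullet+1)}\wedge Z)\bigr),\]
where $\tau_{\geq w}$ is the $(w-1)$-connected cover. We use two standard properties of
this construction (see~\cite{L,GIKR}). The spectral sequence of the totalization has as
its $E_{2}$-term the part of the Adams--Novikov $E_{2}$-term for $Z$ of internal degree
at least $w$. Also, the image of $\pi_{t}(F^{w}Z)\to\pi_{t}(Z)$ consists of the elements
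of filtration at least $w-t$.

Take $w=t+s$. As $V$ is increasing, Lemma~\ref{ext} shows that the $E_{2}$-term for
$F^{w}(Y\wedge C\eta)$ vanishes in total degree $t$, and that it has only finitely many
nonzero groups in any total degree. Hence $\pi_{t}(F^{w}(Y\wedge C\eta))=0$. This
proves~(a).

In each cosimplicial degree, the cofibration $Y\to Y\wedge C\eta\to\Sigma^{2}Y$ gives a
short exact sequence of homotopy groups, since $\eta$ acts trivially on $MU$-modules.
So it remains a cofibration after applying $\tau_{\geq w}$, and hence after applying
$F^{w}$. As $F^{w}\Sigma^{2}Y\simeq\Sigma^{2}F^{w-2}Y$, we obtain an exact sequence
\[\pi_{t-1}(F^{w-2}Y)\longrightarrow\pi_{t}(F^{w}Y)\longrightarrow
     \pi_{t}(F^{w}(Y\wedge C\eta))=0\]
in which the left map covers multiplication by $\eta$ on $\pi_{\ast}(Y)$. Lift $x$ to the
middle group and then to the left group, and let $x'$ be its image in $\pi_{t-1}(Y)$.
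Then $x=\eta x'$, and $x'$ has filtration at least $(w-2)-(t-1)=s-1$.
\end{proof}

\begin{proposition}
   \label{line}
   Let $x\in\pi_{t}(Y)$ have filtration at least $s$. Then $x=0$ in each of the
   following cases:
   \begin{letterlist}
      \item $s\geq 4$ and $t<V(s-3)+3$;
      \item $s=5$ and $t=9$.
   \end{letterlist}
\end{proposition}

\begin{proof}
In case~(a) we have $t-i<V(s-i)$ for $0\leq i\leq 3$. So Lemma~\ref{divide}~(b) can be
applied four times, showing that $x$ is divisible by $\eta^{4}=0$.

In case~(b) we have $9<V(5)$, $8<V(4)$ and $7<V(3)$. So $x=\eta^{3}y$, where
$y\in\pi_{6}(Y)$ has filtration at least $2$. Choose a finite wedge $W$ of copies of
$\sph$ and a map $W\to Y$ which is onto on $\pi_{0}$. If $Y'$ is its cofibre then
$\Sigma^{-1}Y'$ is connective. As $5<V(2)$, Lemma~\ref{divide}~(a) shows that $y$ maps
to zero in $\pi_{6}(Y'\wedge C\eta)$. Therefore the image of $y$ in
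$\pi_{6}(Y\wedge C\eta)$ comes from $\pi_{6}(W\wedge C\eta)$.

By~\cite{To}, $\pi_{4}(\sph)=\pi_{5}(\sph)=0$ and
$\pi_{6}(\sph)\cong\mathbb{Z}/2\mathbb{Z}$, so $\pi_{6}(C\eta)\cong\mathbb{Z}/2\mathbb{Z}$.
Hence $2y$ maps to zero in $\pi_{6}(Y\wedge C\eta)$, that is, $2y=\eta z$ for some $z$.
Let $\nu$ generate $\pi_{3}(\sph)$. The relations $\eta^{3}=12\nu$ and $\nu\eta=0$ now
give $x=12\nu y=6\nu\eta z=0$.
\end{proof}

\section{The proof of Theorem~\ref{bounds}~(a) and~(b)}
\label{sec:upper}

Taking $k=1$ in Proposition~\ref{method} shows that
\begin{equation}
  \label{criterion}
  \mbox{if $e^{j}=0$ and $6j\geq d+3$, then $\cat(Sp(n))\leq j-1$.}
\end{equation}
By Proposition~\ref{filtration}, we may apply Proposition~\ref{line} to $e^{j}$ with
$t=d-3j$ and $s=j-n$.

\begin{proof}[Proof of Theorem~\ref{bounds}~(a)]
For $n=4$ we have $d=36$. Take $j=9$, so that $t=9$ and $s=5$. Then $e^{9}=0$ by
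Proposition~\ref{line}~(b), and~(\ref{criterion}) gives $\cat(Sp(4))\leq 8$.

For $n=5$ we have $d=55$. Take $j=12$, so that $t=19$ and $s=7$. As $19<V(4)+3$,
Proposition~\ref{line}~(a) shows that $e^{12}=0$, and~(\ref{criterion}) gives
$\cat(Sp(5))\leq 11$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bounds}~(b)]
Let $j-1$ be the maximum in the statement. From its second entry, $6j\geq d+3$. From
its first entry, $j>(n^{2}+3n)/4+2$. This implies that $s=j-n\geq 4$ and that
$8j>d+5n+16$. The last inequality can be rewritten as $t<5s-16$. As
$5s-16\leq V(s-3)+3$, Proposition~\ref{line}~(a) shows that $e^{j}=0$. Now
apply~(\ref{criterion}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{HScor}]
For $n\leq 3$ the right side of~(\ref{HSbound}) is the known value of the category. For
$n=4,\ldots,10$, Theorem~\ref{bounds} gives the upper bounds $8$, $11$, $15$, $19$, $24$,
$29$ and $35$, and these are the values of the right side of~(\ref{HSbound}). For large
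$n$, use Theorem~\ref{main}.
\end{proof}

\section{The proof of Theorem~\ref{bounds}~(c)}
\label{sec:lower}

If a product of $c$ reduced classes is nonzero in a multiplicative cohomology theory,
then the category is at least $c$. Generalized cohomology was used in this way for
$Sp(n)$ by Iwase and Mimura~\cite{IM}, and for quaternionic Stiefel manifolds by
Kishimoto~\cite{K}. We work in symplectic cobordism, where the squares of the generators
can be expressed through Ray's elements.

Let $p_{i}$ be the $i^{th}$ Pontrjagin class in $MSp$-cohomology, let $L$ be the
canonical quaternionic line bundle over $\hp^{\infty}$, and let $y=p_{1}(L)$. Let
$\zeta$ be the M\"{o}bius bundle over $S^{1}$ and let $\sigma\in MSp^{1}(S^{1})$ be the
suspension class. Ray's elements $\theta_{j}\in MSp_{4j-3}$ are defined by the equation
\begin{equation}
  \label{Ray}
  p_{1}(\zeta\otimes_{\mathbb{R}}L)=y+\sigma\sum_{j\geq 1}\theta_{j}y^{j}
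\end{equation}
on $S^{1}\times\hp^{\infty}$. They satisfy $2\theta_{j}=0$, and
$\theta_{1}=\eta$~\cite{Ray}. Put $\theta_{j}=0$ for $j\leq 0$. The following is
contained in the work of Vershinin~\cite{V}.

\begin{theorem}
   \label{triple}
   There are integers $a,b,c\geq 1$ such that $\theta_{a}\theta_{b}\theta_{c}\neq 0$ in
   $MSp_{\ast}$.~$\qqed$
\end{theorem}

The identity map of $Sp(n)$ is the clutching function of a quaternionic bundle over
$S^{1}\times Sp(n)$. Write its $i^{th}$ Pontrjagin class as $\sigma x_{i}$. Then $x_{i}$
is the cohomology suspension of $p_{i}$, so it is a reduced, primitive class in
$MSp^{4i-1}(Sp(n))$. It is zero for $i>n$. The images of $x_{1},\ldots,x_{n}$ generate
the exterior algebra $H^{\ast}(Sp(n);\mathbb{Z})$. So the Atiyah--Hirzebruch spectral
sequence collapses, and the square-free monomials in $x_{1},\ldots,x_{n}$ form an
$MSp_{\ast}$-basis for $MSp^{\ast}(Sp(n))$.

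\begin{lemma}
   \label{square}
   In $MSp^{\ast}(Sp(n))$ we have $x_{i}^{2}=\sum_{j\geq 1}\theta_{j}x_{2i+j-1}$.
\end{lemma}

\begin{proof}
Let $\widetilde{Q}$ be the space of pairs $(\ell,g)$ with $\ell\in\hp^{n-1}$ and
$g\in Sp(\ell)$. This is an $S^{3}$-bundle over $\hp^{n-1}$. Collapsing the section $g=1$
gives the quasi-projective space $Q$, which is the Thom space of a $3$-plane bundle
with zero section $g=-1$. Extending $g$ by the identity on $\ell^{\perp}$ defines a map
$Q\to Sp(n)$, and $H_{\ast}(Sp(n);\mathbb{Z})$ is the exterior algebra on the reduced
homology of $Q$~\cite{J}.

Over $S^{1}\times\widetilde{Q}$ the clutched bundle splits as $L'\oplus L^{\perp}$, where
$L'$ is obtained from $L$ by clutching with $g$. Write $p_{1}(L')=y+\sigma U$. The class
$U$ vanishes on the section $g=1$ and restricts to a generator on each fibre, so it is a
Thom class on $Q$. The total Pontrjagin class of $L'\oplus L^{\perp}$ is
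$(1+y+\sigma U)(1+y)^{-1}$. Therefore $x_{i}$ restricts to $(-y)^{i-1}U$ on $Q$.

On the zero section $L'=\zeta\otimes_{\mathbb{R}}L$. So by~(\ref{Ray}) the Euler class
associated to $U$ is $\sum_{j}\theta_{j}y^{j}$, and hence
$U^{2}=\sum_{j}\theta_{j}y^{j}U$. As $2\theta_{j}=0$, signs may be ignored, and the two
sides of the asserted formula have the same restriction to $Q$.

Both sides are primitive. This is clear on the right, and on the left it holds because
$x_{i}$ is primitive of odd degree. Now the multiplication map
$Q^{\times n}\to Sp(n)$ is onto in integral homology, and the Atiyah--Hirzebruch spectral
sequences of both spaces collapse. So this map is injective in $MSp$-cohomology. It
sends a primitive class to the sum of its restrictions to the $n$ factors. Thus a
primitive class is determined by its restriction to $Q$, and the formula follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bounds}~(c)]
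Take $a$, $b$ and $c$ as in Theorem~\ref{triple}. Put $i_{1}=1$ and
$m_{1}=2i_{1}+a-1$. Choose $i_{2}$ with $2i_{2}>m_{1}$ and put $m_{2}=2i_{2}+b-1$.
Choose $i_{3}$ with $2i_{3}>m_{2}$ and put $m_{3}=2i_{3}+c-1$. Then
$m_{1}<m_{2}<m_{3}$. For $n\geq m_{3}$, consider the product of $n+3$ reduced classes
\[\xi=x_{i_{1}}^{2}\,x_{i_{2}}^{2}\,x_{i_{3}}^{2}
     \pr\]
where $\pr$ is the product of the $n-3$ classes $x_{m}$ with $1\leq m\leq n$ and
$m\notin\{m_{1},m_{2},m_{3}\}$.

Expanding the three squares by Lemma~\ref{square} writes $\xi$ as a linear combination
of monomials with $n$ factors. If such a monomial has a repeated factor then, by further
use of Lemma~\ref{square}, it is a combination of basis monomials with fewer than $n$
factors. So the coefficient of $x_{1}\cdots x_{n}$ in $\xi$ is the determinant of the
$3\times 3$ matrix with entries $\theta_{m_{\alpha}-2i_{\beta}+1}$. Signs again play no
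role. By the choice of indices, the entries with $\beta>\alpha$ are zero and the diagonal
entries are $\theta_{a}$, $\theta_{b}$ and $\theta_{c}$. Thus the coefficient is
$\theta_{a}\theta_{b}\theta_{c}\neq 0$. Hence $\xi\neq 0$, and $\cat(Sp(n))\geq n+3$.
\end{proof}

\begin{remark}
All fourfold products of Ray's elements vanish~\cite{B}, so this argument cannot be
continued to give $n+4$.
\end{remark}

\end{document}
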